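\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem A}
\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}

\title{Sharp bounds on the number of sets\\ with few arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge3$. For all $n$, $m$ and $t$ we determine, up to a factor $e^{O(m)}$ and in terms of the extremal function $r_k$, the number of $m$-element subsets of $[n]$ with at most $t$ arithmetic progressions of length $k$. This gives the optimal dependence between the constants in the sparse counting version of Szemer\'edi's theorem. For almost all scales of the parameters we obtain the count up to a factor $e^{o(m)}$, in terms of a related extremal function. We also find the order of the largest progression-free subset of a random set of any density. Finally, for every $k\ge 3$, we show that $[n]$ has $2^{(1+o(1))r_k(n)}$ progression-free subsets for all $n$ in a set of logarithmic density one. This estimate, asked for by Cameron and Erd\H os, was known only for $k\ge5$ and infinitely many $n$.
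\end{abstract}

\section{Introduction}

Throughout, $k\ge3$ is fixed. A \emph{$k$-AP} is a set $\{a,a+d,\dots,a+(k-1)d\}$ of integers with $d\ge1$. We write $\ap(B)$ for the number of $k$-APs in $B$, and $r(B)$ for the largest size of a $k$-AP-free subset of $B$. Put $r(n)=r_k(n)=r([n])$ and
\[
 \rho(x)=r(\lceil x\rceil)/\lceil x\rceil\qquad(x>0).
\]
For integers $1\le m\le n$ and $t\ge0$, let $N(n,m,t)$ be the number of $m$-element sets $S\subseteq[n]$ with $\ap(S)\le t$. The random set $[n]_p$ contains each element of $[n]$ independently with probability $p$. Constants implied by $O$, $\ll$, $\gg$ and $\asymp$ depend only on $k$ and on any subscripts.

\subsection{Previous results}

Our starting point is the main theorem of Nenadov's paper \cite{Nen}, which gives a short proof of the following result of Balogh, Morris and Samotij \cite{BMS} and Saxton and Thomason \cite{ST}.

\begin{known}
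For every $\beta>0$ there are $C,\gamma>0$ such that, if $m\ge Cn^{1-1/(k-1)}$, then all but at most $\beta^m\binom nm$ of the $m$-element subsets of $[n]$ contain at least $\gamma n^2(m/n)^k$ $k$-APs.
\end{known}

It implies the theorem of Conlon and Gowers \cite{CG} and Schacht \cite{Sch} that $r([n]_p)=o(np)$ with high probability if $np^{k-1}\to\infty$. The strongest results we know of in which $\beta$ tends to zero with $n$ are the following.

\begin{itemize}
\item Balogh, Liu and Sharifzadeh \cite{BLS} showed that if $r(n)\le n/h(n)$ with $h(n)\le(\log n)^c$, then $N(n,m,0)\le\binom{O_{c,\varepsilon}(n/h(n))}{m}$ for $m\ge n^{1-1/(k-1)+\varepsilon}$. They deduced that $r([n]_p)\ll_{c,\varepsilon} np/h(n)$ with high probability for $p\ge n^{-1/(k-1)+\varepsilon}$.
\item Let $F(n)$ be the number of $k$-AP-free subsets of $[n]$. Cameron and Erd\H os \cite{CE} asked whether $F(n)=2^{(1+o(1))r(n)}$. It was shown in \cite{BLS} that $F(n)=2^{O(r(n))}$ for infinitely many $n$. Morris, Ortega and Ru\'e \cite{MOR} recently proved this for all $n$. For $k\ge5$ they also proved that $F(n)=2^{(1+o(1))r(n)}$ for infinitely many $n$.
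\end{itemize}

In a different direction, Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} found the logarithmic asymptotics of the probability that $[n]_p$ is $k$-AP-free when $np^{k-1}$ is a small enough constant. Kozma and Samotij \cite{KS} and Kwan and Pham \cite{KP} reduce general lower-tail problems to variational problems.

\subsection{New results}

The count $N(n,m,t)$ is governed by the single parameter
\[
 K=K(n,m,t)=\frac{n^2(m/n)^k}{m+t}.
\]
Call a positive integer $M$ \emph{$K$-admissible} if $M\rho(M)^{k-1}\le K$, and define
\[
 b(K)=\min\{\rho(M): M\text{ is $K$-admissible}\},
\]
with $b(K)=1$ if there is no such $M$. Behrend's construction \cite{Beh} gives
\begin{equation}\label{eq:behrend}
 \rho(M)\ge \exp\bigl(-O(\sqrt{\log M})\bigr)\qquad(M\in\mathbb N).
\end{equation}
Hence every $K$-admissible $M$ satisfies $M\ll K^2$, the minimum exists, and
\begin{equation}\label{eq:b}
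 \exp\bigl(-O(\sqrt{\log 2K})\bigr)\le b(K)\le\rho(\lfloor K\rfloor)\qquad(K\ge1).
\end{equation}
In particular $b(K)\to0$ as $K\to\infty$, by Szemer\'edi's theorem \cite{Sz}.

\begin{theorem}\label{thm:main}
There is $A=A(k)$ such that, for all $n,m,t$ with $N(n,m,t)>0$,
\[
 \Bigl(\frac{b(K)}{A}\Bigr)^m\binom nm\le N(n,m,t)\le\bigl(A\,b(K)\bigr)^m\binom nm .
\]
\end{theorem}

So the best $\beta$ in Theorem A is determined up to a constant factor, with no restriction on how the parameters depend on $n$. An answer in terms of $r$ is unavoidable, because $N(n,m,0)>0$ exactly when $m\le r(n)$.

For fixed $\beta$ the result takes the following form. Let $W(\alpha)$ be the least positive integer $M$ with $r(M)\le\alpha M$.

\begin{corollary}\label{cor:constants}
There is $A=A(k)$ such that the following holds for $0<\beta<1/A$ and $C,\gamma>0$. Put $\Gamma=\min\{C^{k-1},1/\gamma\}$.
\begin{enumerate}[(i)]
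\item If $\Gamma\ge\beta^{k-1}W(\beta/A)$, then the conclusion of Theorem A holds for all $n$.
\item If $\Gamma<\beta^{k-1}W(A\beta)$, then it fails for all sufficiently large $n$.
\end{enumerate}
\end{corollary}

Thus every upper bound in Szemer\'edi's theorem, such as those of \cite{KM,LSS,Rag} or the one announced in \cite{OAI}, transfers to Theorem A with only a constant-factor loss in $\beta$. We do not use any of these bounds.

For most values of $K$ the factor $A^m$ can be removed too, if we use a different extremal function. For nonempty $B\subseteq[n]$ put $\kappa(B)=K(n,|B|,\ap(B))$. Let $\ex(n,K)$ be the largest size of a set with $\kappa(B)\ge K$, or $0$ if there is none. Note that $N(n,m,t)$ counts precisely the $m$-sets $S$ with $\kappa(S)\ge K(n,m,t)$.

\begin{theorem}\label{thm:asymp}
For every $\varepsilon>0$ and every $n$ there is a set $E$ of nonnegative integers, with $|E\cap[0,J)|\ll_\varepsilon\sqrt J$ for all $J\in\mathbb N$, such that the following holds. If $N(n,m,t)>0$, $K\ge1$ and $\lfloor\log_2K\rfloor\notin E$, then
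\[
 e^{-\varepsilon m}\binom{\ex(n,K)}m\le N(n,m,t)\le e^{\varepsilon m}\binom{\ex(n,K)}m .
\]
\end{theorem}

For example, if $t=0$ and $m$ runs from $n^{1-1/(k-1)}$ to $r(n)$, then $\lfloor\log_2K\rfloor$ takes $(1-o(1))\log_2n$ values. Only $O_\varepsilon(\sqrt{\log n})$ of them are exceptional.

Next we give the order of magnitude in the random Szemer\'edi theorem.

\begin{theorem}\label{thm:random}
If $p=p(n)\in(0,1]$ and $np\to\infty$, then with high probability
\[
 r([n]_p)\asymp np\,\rho(np^{k-1}).
\]
\end{theorem}

Our last theorem answers the Cameron--Erd\H os question for every $k\ge3$ at almost every scale. The integers $n$ it covers have logarithmic density one.

\begin{theorem}\label{thm:CE}
Fix $\sigma,\tau>0$ with $\sigma+\tau<1/2$. There is a set $G\subseteq\mathbb N$ of natural density one such that the following hold for all large $n$ with $\lfloor\log_2n\rfloor\in G$.
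\begin{enumerate}[(i)]
\item $2^{r(n)}\le F(n)\le2^{(1+(\log n)^{-\sigma})r(n)}$.
\item If $r(n)\exp(-(\log n)^\tau)\le m\le r(n)$, then
\[
 \binom{r(n)}m\le N(n,m,0)\le \exp\bigl(m(\log n)^{-\sigma}\bigr)\binom{r(n)}m .
\]
\item If $p\ge\exp(-(\log n)^\tau)$, then $r([n]_p)=(1+o(1))\,p\,r(n)$ with high probability.
\end{enumerate}
\end{theorem}

We do not settle the Cameron--Erd\H os question for all $n$.

\subsection{Method and credit}

The main tool is a container lemma (Lemma~\ref{lem:container}) that applies to every set, progression-free or not, and gives containers of small maximum degree. Selecting the fingerprint by conditioning a hard-core measure is an idea of Campos and Samotij \cite{CS}. We use a measure that penalises progressions instead of forbidding them, as in \cite{JPPS}. Iterating with geometrically shrinking fingerprints goes back to Morris and Saxton \cite{MS}; see also \cite{FMS,MOR}.

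Lemmas~\ref{lem:rho} and~\ref{lem:R} use standard product constructions and the averaging argument of Varnavides \cite{Var}; compare \cite{BLS,MOR}. The use of prime differences, and of Behrend's bound to find scales where $\rho$ varies slowly, follows \cite{BLS}. Apart from textbook facts, the proofs of the four theorems use only \eqref{eq:behrend}.

\section{The largest sets with few progressions}

We use the following observation several times.
\begin{itemize}
\item[$(*)$] If $u_1,\dots,u_k\in[M]$ form an arithmetic progression modulo some $q\ge2M$, then they are all equal or they form a $k$-AP.
\end{itemize}
Indeed, each $u_{i-1}-2u_i+u_{i+1}$ is divisible by $q$ and has absolute value less than $2M$.

\begin{lemma}\label{lem:rho}
For $0<x\le y$ we have
\[
 (x/y)^{1/(2k)}\rho(x)\ll\rho(y)\le\bigl(1+\lceil x\rceil/\lceil y\rceil\bigr)\rho(x)\le2\rho(x).
\]
In particular, $y\rho(y)^{k-1}\gg(y/x)^{1/2}\,x\rho(x)^{k-1}$.
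\end{lemma}

\begin{proof}
Let $M=\lceil x\rceil$ and $M'=\lceil y\rceil$. The upper bound follows from $r(M')\le\lceil M'/M\rceil r(M)$. If $M'<2M$, then $\rho(y)\ge\rho(x)/2$. Otherwise let $L=\lfloor M'/(2M)\rfloor$, so that $M'/(4M)\le L\le y/x$. Take largest $k$-AP-free sets $U\subseteq[M]$ and $U'\subseteq[L]$, and consider
\[
 \{u+2M(u'-1):u\in U,\ u'\in U'\}\subseteq[M'].
\]
By $(*)$, the coordinate $u$ is constant along any $k$-AP in this set. The coordinates $u'$ would then form a $k$-AP, so the set is $k$-AP-free. By \eqref{eq:behrend}, $\rho(y)\ge\rho(x)\rho(L)/4\gg L^{-1/(2k)}\rho(x)$.
\end{proof}

Let $\Delta(B)$ be the largest number of $k$-APs in $B$ through a single element. Define
\[
 R(D)=\max\{|B|:B\subseteq[n],\ \Delta(B)\le D\}.
\]

\begin{lemma}\label{lem:R}
Let $D\ge1$.
\begin{enumerate}[(a)]
\item If $B\subseteq[n]$ and $\ap(B)\le D|B|$, then $|B|\le8n\rho(n/D)$.
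\item $\frac12n\rho(n/D)\le R(D)\le8n\rho(n/D)$.
\item $R(LD)\ll L^{1/(2k)}R(D)$ for all $L\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=\lceil n/D\rceil\le n$.

(a) Choose a prime $q\in(2n,4n]$ and regard $[n]$ as a subset of $\mathbb Z_q$. Let $\phi$ be a uniformly random affine bijection of $\mathbb Z_q$, and let $X=\{x\in[M]:\phi(x)\in B\}$. Then $\E|X|=M|B|/q$. By $(*)$, $\phi$ maps the $k$-APs in $X$ injectively to $k$-APs in $B\cap\phi([M])$. Two given distinct points both lie in $\phi([M])$ with probability $M(M-1)/(q(q-1))$. Hence
\[
 \E\ap(X)\le D|B|\frac{M(M-1)}{q(q-1)}\le\frac{M|B|}{2q}.
\]
Deleting one point from each $k$-AP shows that $|X|-\ap(X)\le r(M)$. Taking expectations gives $|B|\le2q\rho(M)\le 8n\rho(n/D)$.

(b) The upper bound follows from (a). For the lower bound, take a largest $k$-AP-free set $U\subseteq[M]$. Let $B$ consist of those $x\in[n]$ for which $x+s$ is congruent modulo $2M$ to an element of $U$. By averaging, we can choose $s$ so that $|B|\ge n\rho(M)/2$. By $(*)$, every $k$-AP in $B$ has common difference divisible by $2M$. Therefore
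\[
 \Delta(B)\le k\cdot\frac{n}{2M(k-1)}\le \frac nM\le D.
\]

(c) Combine (b) with Lemma~\ref{lem:rho}.
\end{proof}

\begin{lemma}\label{lem:ex}
Let $K>0$ and $L\ge1$.
\begin{enumerate}[(a)]
\item $\ex(n,K/L)\ll_L n\,b(K)$.
\item If $m\ge1$ and $K\le m^{k-1}/n^{k-2}$, then $n\,b(K)\ll_L\max\{m,\ex(n,LK)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b(K)$.

(a) We may assume that $b<1$, so $b=\rho(M)$ for some $K$-admissible $M$. Suppose $\kappa(B)\ge K/L$, and put $\alpha=|B|/n$ and $x=n/(1+\ap(B)/|B|)$. Then $\kappa(B)=\alpha^{k-1}x$, so $Mb^{k-1}\le L\alpha^{k-1}x$. Also $\alpha\le8\rho(x)$ by Lemma~\ref{lem:R}(a).

We must show that $\alpha\ll_Lb$, and may assume that $\alpha\ge b$. If $x\ge M$, then $\alpha\le16b$ by Lemma~\ref{lem:rho}. If $x<M$, the same lemma gives
\[
 \alpha\ll(M/x)^{1/(2k)}b\ll_L(\alpha/b)^{1/2}b,
\]
and again $\alpha\ll_Lb$.

(b) Let $M_0$ be the least positive integer that is not $K$-admissible. Either $M_0=1$, or $M_0-1$ is admissible and $\rho(M_0)\ge\rho(M_0-1)/2$. In both cases $\rho(M_0)\ge b/2$. Let $M=\Lambda M_0$, where $\Lambda$ is a large integer depending only on $k$ and $L$.

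Suppose $M\le n$. Lemma~\ref{lem:R}(b) gives a set $B$ with $\Delta(B)\le n/M$ and $|B|\ge n\rho(M)/2$. By Lemma~\ref{lem:rho}, we have $|B|\gg_\Lambda nb$ and
\[
 \kappa(B)\ge\bigl(\rho(M)/2\bigr)^{k-1}M/2\gg\Lambda^{1/2}M_0\rho(M_0)^{k-1}>\Lambda^{1/2}K .
\]
For large $\Lambda$ this gives $\kappa(B)\ge LK$, so $\ex(n,LK)\gg_Lnb$.

Suppose $M>n$. If $M_0=1$, then $nb\le n<\Lambda m$. Otherwise
\[
 nb^{k-1}\le2\Lambda(M_0-1)\rho(M_0-1)^{k-1}\le2\Lambda K\le2\Lambda m^{k-1}/n^{k-2}.
\]
In both cases $nb\ll_Lm$.
\end{proof}

\section{Containers}

The next lemma uses only one property of progressions: two distinct integers lie in at most $k^2$ common $k$-APs.

\begin{lemma}\label{lem:container}
There is $A_0=A_0(k)\ge1$ such that the following holds. Given $V\subseteq[n]$ and $p,\theta\in(0,1]$, one can assign to every $T\subseteq V$ a set $C(T)\subseteq V\setminus T$ so that:
\begin{enumerate}[(a)]
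\item every $S\subseteq V$ satisfies $T\subseteq S\subseteq T\cup C(T)$ for some $T$ with $|T|\le A_0\bigl(p|V|+\theta\ap(S)\bigr)$;
\item $\Delta(C(T))\le A_0/(\theta p^{k-1})$ for every $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=\frac12e^{-k-k^4}$, $\xi=c^2/8$ and $q=p/(1+p)$. Note that $\xi<1/(2k)$ and $p/2\le q\le p$. Let $X$ be the random subset of $V$ with
\[
 \P(X=Y)=Z^{-1}p^{|Y|}e^{-\theta\ap(Y)}\qquad(Y\subseteq V).
\]
The normalising constant satisfies $Z\le(1+p)^{|V|}\le e^{p|V|}$. Write $\P_T$ and $\E_T$ for probability and expectation conditional on $T\subseteq X$.

Let $d_Y(v)$ be the number of $k$-APs $P$ with $v\in P$ and $P\setminus\{v\}\subseteq Y$. This is increasing in $Y$ and does not depend on whether $v\in Y$. Say that $Y$ \emph{blocks} $v$ if $\theta d_Y(v)\ge1$. Define
\[
 C(T)=\{v\in V\setminus T:\ \P_T(X\text{ blocks }v)<\xi\}.
\]
For $v\in V\setminus T$ we have
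\[
 \P_T\bigl(v\in X\mid X\setminus\{v\}\bigr)=\frac{p}{p+e^{\theta d_X(v)}}.
\]
This is always at most $q$. If $X$ blocks $v$, it is at most $p/(p+e)\le2q/3$. Therefore
\begin{equation}\label{eq:marginal}
 \P_T(v\in X)\le q\bigl(1-\tfrac13\P_T(X\text{ blocks }v)\bigr).
\end{equation}

\emph{Proof of (a).} Start with $T=\emptyset$. While there is some $v\in S\setminus(T\cup C(T))$, add it to $T$. At the end, $T\subseteq S\subseteq T\cup C(T)$. By \eqref{eq:marginal}, each step multiplies $\P(T\subseteq X)$ by at most $pe^{-\xi/3}$. So the final set $T$ satisfies
\[
 p^{|T|}e^{-\theta\ap(S)-p|V|}\le\P(X=T)\le\P(T\subseteq X)\le p^{|T|}e^{-\xi|T|/3}.
\]
Hence $|T|\le(3/\xi)(p|V|+\theta\ap(S))$.

\emph{Proof of (b).} Fix $T$. Applying \eqref{eq:marginal} repeatedly, enlarging the conditioning set each time, gives
\begin{equation}\label{eq:upper}
 \P_T(B\subseteq X)\le q^{|B|}\qquad(B\subseteq V\setminus T).
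\end{equation}
We claim that
\begin{equation}\label{eq:lower}
 \P_T(B\subseteq X)\ge cq^{k-1}\qquad(B\subseteq C(T),\ |B|=k-1).
\end{equation}
With $\P_T$-probability at least $1-k\xi\ge1/2$, the set $X$ blocks no element of $B$, and then neither does $X\setminus B$. Fix a value $Y$ of $X\setminus B$ that blocks no element of $B$. At most $k^4$ progressions meet $B$ in two or more points, so
\[
 \theta\bigl(\ap(Y\cup B)-\ap(Y)\bigr)\le\sum_{u\in B}\theta d_Y(u)+k^4\le k+k^4 .
\]
Consequently
\[
 \P_T(B\subseteq X\mid X\setminus B=Y)
 =\frac{p^{|B|}e^{-\theta\ap(Y\cup B)}}{\sum_{B'\subseteq B}p^{|B'|}e^{-\theta\ap(Y\cup B')}}
 \ge q^{k-1}e^{-k-k^4}.
\]
This proves \eqref{eq:lower}.

Now let $v\in C(T)$ lie in exactly $h$ of the $k$-APs contained in $C(T)$. Put $\mu=hq^{k-1}$, and suppose that $\theta\mu\ge2/c$. In particular $\mu\ge k^3$. Let $U$ count those of the $h$ progressions $P$ for which $P\setminus\{v\}\subseteq X$, so that $U\le d_X(v)$. Each set $P\setminus\{v\}$ meets at most $k^3$ of the sets $P'\setminus\{v\}$, itself included. By \eqref{eq:lower} and \eqref{eq:upper},
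\[
 \E_TU\ge c\mu,\qquad \E_TU^2\le\mu^2+k^3\mu\le2\mu^2 .
\]
The Paley--Zygmund inequality gives $\P_T(U\ge c\mu/2)\ge c^2/8=\xi$. But $U\ge c\mu/2$ implies that $X$ blocks $v$, which contradicts $v\in C(T)$. Hence $\theta\mu<2/c$, and so $h\le2^k/(c\theta p^{k-1})$. We may take $A_0=\max\{3/\xi,2^k/c\}$.
\end{proof}

We now iterate, so that the cost of the fingerprint $T$ is measured against the size of the final container rather than against $n$.

\begin{proposition}\label{prop:iterate}
Let $p,\theta\in(0,1]$, $t\ge0$ and $v\ge R\bigl(A_0/(\theta p^{k-1})\bigr)$. Put $s=pv+\theta t$. There is a family $\F$ of pairs $(T,C)$ of disjoint subsets of $[n]$, with $|T|\ll s$ and $|C|\le v$, such that:
\begin{enumerate}[(a)]
\item every $S\subseteq[n]$ with $\ap(S)\le t$ satisfies $T\subseteq S\subseteq T\cup C$ for some $(T,C)\in\F$;
\item for all $z>0$ and $u\in(0,1]$,
\[
 \sum_{(T,C)\in\F}z^{|T|}\le\exp\bigl(O(s\log(e/u)+uzv)\bigr).
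\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $j\ge0$ put
\[
 p_j=2^{-j}p,\qquad\theta_j=2^{-j}\theta,\qquad v_j=R\bigl(A_0/(\theta_jp_j^{k-1})\bigr),\qquad s_j=A_0(p_jv_{j+1}+\theta_jt).
\]
Lemma~\ref{lem:R}(c) with $L=2^{kj}$ gives $v_j\ll2^{j/2}v$. Hence $s_j\ll2^{-j/2}s$. Choose $h\ge1$ with $v_h=n$.

Start with $V_h=[n]$. For $j=h-1,\dots,0$ in turn, choose any $T_j\subseteq V_{j+1}$ with $|T_j|\le s_j$, and let $V_j=C(T_j)$ be given by Lemma~\ref{lem:container} for $(V_{j+1},p_j,\theta_j)$. Then $V_j\subseteq V_{j+1}\setminus T_j$ and $|V_j|\le v_j$. Let $\F$ consist of all the pairs $(T_0\cup\dots\cup T_{h-1},V_0)$ that arise in this way. The size bounds hold because $\sum_js_j\ll s$.

For (a), apply Lemma~\ref{lem:container}(a) at step $j$ to the set $S\cap V_{j+1}$, which contains at most $t$ progressions.

For (b), put $u_j=2^{-j}u\le1$. Whatever $V_{j+1}$ is,
\[
 \sum_{T_j\subseteq V_{j+1},\ |T_j|\le s_j}z^{|T_j|}\le u_j^{-s_j}(1+u_jz)^{v_{j+1}}.
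\]
The sets $T_j$ are disjoint, so the sum in (b) is at most the product of these bounds. The logarithm of that product is at most
\[
 \sum_{j\ge0}\Bigl(s_j\log\frac{2^j}u+2^{-j}uzv_{j+1}\Bigr)\ll s\log(e/u)+uzv.\qedhere
\]
\end{proof}

\section{Counting sets of a given size}

Write $\psi(\eta)=\eta\log(e/\eta)$ for $0<\eta\le1$. For integers $1\le m\le a\le a'\le(1+\eta)a$ we have
\begin{equation}\label{eq:binom}
 \binom{a'}m\le e^{2\psi(\eta)m}\binom am .
\end{equation}
Indeed, since $a-i\ge a(m-i)/m$, the ratio of the two binomial coefficients is
\[
 \prod_{i=0}^{m-1}\Bigl(1+\frac{a'-a}{a-i}\Bigr)\le\prod_{j=1}^m\Bigl(1+\frac{\eta m}j\Bigr)\le\exp\Bigl(m\int_0^1\log(1+\eta/x)\,dx\Bigr),
\]
and the integral equals $(1+\eta)\log(1+\eta)+\eta\log(1/\eta)\le2\psi(\eta)$.

\begin{lemma}\label{lem:count}
Let $a\ge m$ be an integer, let $0<\eta\le1$, and put $D=A_0\eta^{-k}(1+t/m)(a/m)^{k-1}$. If $R(D)\le a$, then
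\[
 N(n,m,t)\le e^{O(\psi(\eta)m)}\binom am .
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:iterate} with $p=\eta m/a$, $\theta=\eta m/(m+t)$ and $v=a$. This is allowed because $A_0/(\theta p^{k-1})=D$. We have $s\le2\eta m$.

Put $z=2m/(\eta a)$. For $0\le j\le m$,
\[
 \binom a{m-j}\Big/\binom am=\prod_{i=0}^{j-1}\frac{m-i}{a-m+i+1}\le e^{\eta m}z^j.
\]
Indeed, if $a\ge2m$ the product is at most $(2m/a)^j$. If $a<2m$ it is at most $\binom mj\le\eta^{-j}(1+\eta)^m$, and $\eta^{-1}\le z$. Therefore
\[
 N(n,m,t)\le\sum_{(T,C)\in\F,\ |T|\le m}\binom a{m-|T|}\le e^{\eta m}\binom am\sum_{(T,C)\in\F}z^{|T|}.
\]
Now use Proposition~\ref{prop:iterate}(b) with $u=\eta^2$, for which $uzv=2\eta m$.
\end{proof}

\begin{proposition}\label{prop:sandwich}
For every $\varepsilon>0$ there is a positive integer $w=w(k,\varepsilon)$ such that the following holds with $L=2^w$. Suppose $N(n,m,t)>0$. Put $K=K(n,m,t)$, $a_-=\max\{m,\ex(n,LK)\}$ and $a_+=\ex(n,K/L)$. Then $m\le a_-\le\ex(n,K)\le a_+$ and
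\[
 e^{-\varepsilon m}\binom{a_-}m\le N(n,m,t)\le e^{\varepsilon m}\binom{a_+}m .
\]
\end{proposition}

\begin{proof}
Since $N(n,m,t)>0$, we have $\ex(n,K)\ge m$. This gives the first assertion. Let $\eta\le1/2$ be small in terms of $k$ and $\varepsilon$, and choose $w$ so that $L\ge2^kA_0\eta^{-k}$.

\emph{Upper bound.} Take $a=a_+$ in Lemma~\ref{lem:count}. Then $D=A_0\eta^{-k}a^{k-1}/(Kn^{k-2})$ and $D\ge1$. A set $B$ with $|B|>a$ and $\Delta(B)\le D$ would have
\[
 \kappa(B)\ge\frac{a^{k-1}}{2Dn^{k-2}}=\frac{\eta^kK}{2A_0}\ge \frac KL,
\]
contrary to the definition of $a_+$. So $R(D)\le a$, and the lemma applies.

\emph{Lower bound.} Put $a=a_-$ and $m'=m+\lfloor\eta m\rfloor$. By \eqref{eq:binom}, $\binom{m'}m\le e^{2\psi(\eta)m}$. So if $a\le m'$, the bound follows from $N(n,m,t)\ge1$.

Otherwise there is a set $B$ with $|B|=a$ and $\kappa(B)\ge LK$, and hence $\ap(B)\le(a/m)^k(m+t)/L$. The expected number of $k$-APs in a uniformly random $m'$-subset of $B$ is at most
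\[
 (m'/a)^k\ap(B)\le\eta^2(m+t).
\]
Since $t+\lfloor\eta m\rfloor+1\ge\eta(m+t)$, Markov's inequality shows that at least $(1-\eta)\binom a{m'}$ of these subsets contain at most $t+\lfloor\eta m\rfloor$ progressions. From each of them delete $\lfloor\eta m\rfloor$ elements one at a time, taking each from a surviving progression if there is one. This leaves an $m$-set with at most $t$ progressions. Each $m$-set arises at most $\binom{a-m}{m'-m}$ times. Thus, for small $\eta$,
\[
 N(n,m,t)\ge(1-\eta)\frac{\binom a{m'}}{\binom{a-m}{m'-m}}=(1-\eta)\frac{\binom am}{\binom{m'}m}\ge e^{-\varepsilon m}\binom am.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:sandwich} with $\varepsilon=1$. Since $K\le m^{k-1}/n^{k-2}$, Lemma~\ref{lem:ex} gives $a_-\asymp a_+\asymp n\,b(K)$. Now use $(a/m)^m\le\binom am\le(ea/m)^m$ for $a\in\{a_-,a_+,n\}$.
\end{proof}

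\begin{proof}[Proof of Corollary~\ref{cor:constants}]
Let $A_1$ be the constant in Theorem~\ref{thm:main}, and let $A\ge\max\{2,A_1\}$ be large. With $t=\lceil\gamma n^2(m/n)^k\rceil-1$, the conclusion of Theorem A says that $N(n,m,t)\le\beta^m\binom nm$.

(i) We have $1/K\le C^{1-k}+\gamma\le2/\Gamma$, so $K\ge(\beta/A)^{k-1}W(\beta/A)$. Thus $W(\beta/A)$ is $K$-admissible and $b(K)\le\beta/A$. Apply Theorem~\ref{thm:main}.

(ii) Take $m=\lceil Cn^{1-1/(k-1)}\rceil$. As $n\to\infty$ we have $1/K\to C^{1-k}+\gamma>1/\Gamma$. So for large $n$ we have $K\le\Gamma$. Also $m\le r(n)$ by \eqref{eq:behrend}, so $N(n,m,t)>0$.

If $N(n,m,t)\le\beta^m\binom nm$, then Theorem~\ref{thm:main} gives $b(K)\le A\beta<1$. Let $M$ be a $K$-admissible integer with $\rho(M)=b(K)$, and put $W=W(A\beta)$. Then $M\ge W\ge2$ and $\rho(W)\ge\rho(W-1)/2>A\beta/2$. By Lemma~\ref{lem:rho},
\[
 \Gamma\ge M\rho(M)^{k-1}\gg W\rho(W)^{k-1}\gg A^{k-1}\beta^{k-1}W(A\beta).
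\]
The implied constants do not depend on $A$. For large $A$ this contradicts the hypothesis.
\end{proof}

We need one more elementary fact. Let $g$ be nonnegative, finite and nondecreasing on the integers up to $J+w+1$, where $J,w\ge0$. By telescoping, $\sum_{j=0}^J(g(j+w+1)-g(j-w))\le(2w+1)g(J+w+1)$. Hence, for $\xi>0$,
\begin{equation}\label{eq:telescope}
 \#\{0\le j\le J: g(j+w+1)-g(j-w)>\xi\}\le(2w+1)\,g(J+w+1)/\xi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Take $w$ from Proposition~\ref{prop:sandwich} applied with $\varepsilon/2$, and let $\xi>0$ be small in terms of $\varepsilon$. For $j\in\mathbb Z$ put $g(j)=\log(n/\ex(n,2^j))\in[0,\infty]$. This function is nondecreasing. Since $0<\kappa(B)\le n$ for every nonempty $B$, there is a largest $j^*$ with $g(j^*)<\infty$.

For $0\le j\le j^*$, apply Lemma~\ref{lem:ex}(b) with $K=2^j$, $L=1$ and $m=\ex(n,2^j)$. Together with \eqref{eq:b}, it gives $g(j)\ll\sqrt{j+1}$. Let
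\[
 E=\{0\le j\le j^*:g(j+w+1)-g(j-w)>\xi\}.
\]
At most $w+1$ elements of $E$ have $j+w+1>j^*$. Applying \eqref{eq:telescope} to the others gives $|E\cap[0,J)|\ll_\varepsilon\sqrt J$.

Suppose $N(n,m,t)>0$ and $j=\lfloor\log_2K\rfloor\ge0$. Then $j\le j^*$. If $j\notin E$, then
\[
 a_+\le\ex(n,2^{j-w})\le e^\xi\ex(n,2^{j+w+1})\le e^\xi a_- .
\]
By \eqref{eq:binom}, $\binom{a_+}m\le e^{\varepsilon m/2}\binom{a_-}m$. The theorem now follows from Proposition~\ref{prop:sandwich}.
\end{proof}

\section{Random sets}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Put $\mu=np\,\rho(np^{k-1})$ and $D=p^{1-k}$. By Lemma~\ref{lem:rho} and \eqref{eq:behrend}, $\mu\ge np\,\rho(np)/2\to\infty$. By Lemma~\ref{lem:R}, $pR(D)\asymp pR(A_0D)\asymp\mu$.

\emph{Upper bound.} Apply Proposition~\ref{prop:iterate} with the given $p$ and with $\theta=1$, $t=0$, $v=R(A_0D)$, $z=ep$ and $u=1$. This gives
\[
 \sum_{S\subseteq[n],\ \ap(S)=0}(ep)^{|S|}\le(1+ep)^v\sum_{(T,C)\in\F}(ep)^{|T|}\le e^{O(\mu)}.
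\]
So the expected number of $k$-AP-free subsets of $[n]_p$ with at least $\ell$ elements is at most $e^{O(\mu)-\ell}$. This tends to zero when $\ell$ is a large constant multiple of $\mu$.

\emph{Lower bound.} Take $B$ with $|B|=R(D)$ and $\Delta(B)\le D$, and let $X=B\cap[n]_p$. Then $\E|X|=p|B|$ and $\E\ap(X)\le p^kD|B|/k\le p|B|/3$. A $k$-AP in $B$ meets at most $kD$ of the $k$-APs in $B$ in exactly one point, and at most $k^4$ in two or more points. Hence
\[
 \Var\ap(X)\le(kDp^{k-1}+k^4)\,\E\ap(X)\ll p|B|.
\]
Also $\Var|X|\le p|B|$. By Chebyshev's inequality, with high probability
\[
 r([n]_p)\ge|X|-\ap(X)\ge p|B|/2\gg\mu.\qedhere
\]
\end{proof}

\section{The Cameron--Erd\H os question}

\begin{proof}[Proof of Theorem~\ref{thm:CE}]
Choose $\sigma'>\sigma$ and $\tau'>\tau$ with $\sigma'+\tau'<1/2$.

\emph{Step 1: the set $G$.} Let $\delta(x)=\sup_{y\ge x}\rho(y)$, and put $g(j)=-\log\delta(2^j)$ for $j\in\mathbb Z$. The function $g$ is nonnegative and nondecreasing, and $g(j)\ll\sqrt j$ for $j\ge1$ by \eqref{eq:behrend}. Put $w_j=\lceil j^{\tau'}\rceil$ and
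\[
 G=\{j\ge1:g(j+w_j+1)-g(j-w_j)\le j^{-\sigma'}\}.
\]
If $j\in[J]\setminus G$, then $g(j+w_J+1)-g(j-w_J)>J^{-\sigma'}$. By \eqref{eq:telescope}, there are $O(J^{\sigma'+\tau'+1/2})=o(J)$ such $j$. So $G$ has density one.

From now on $n$ is large and $j=\lfloor\log_2n\rfloor\in G$. Write $r=r(n)$, $\varepsilon=j^{-\sigma'}$ and $Q=2^{w_j}$. Then $Q=n^{o(1)}$, and $Q$ exceeds every fixed power of $\exp((\log n)^\tau)$, and so every fixed power of $\log n$. Also $\psi(\varepsilon)=o((\log n)^{-\sigma})$.

\emph{Step 2: supersaturation just above $r$.} We claim that
\begin{equation}\label{eq:RQ}
 R(\sqrt Q)\le(1+4\varepsilon)r .
\end{equation}
For $1\le d\le Q$, the definition of $G$ and Lemma~\ref{lem:rho} give
\[
 \rho(n/d)\le\delta(2^{j-w_j})\le e^\varepsilon\delta(2^{j+w_j+1})\le e^\varepsilon(1+1/Q)\rho(n).
\]
Therefore
\begin{equation}\label{eq:classes}
 d\,r(\lceil n/d\rceil)\le(n+Q)\rho(n/d)\le(1+2\varepsilon)r.
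\end{equation}
Let $B\subseteq[n]$ have $\Delta(B)\le\sqrt Q$, so that $\ap(B)\le\sqrt Q\,|B|$. The common difference of a $k$-AP in $B$ has at most $\log_2n$ prime factors, and there are $\gg Q/\log Q$ primes up to $Q$. So some prime $d\le Q$ divides the common differences of at most
\[
 O\bigl(Q^{-1/2}\log Q\log n\bigr)|B|\le\varepsilon|B|
\]
of the $k$-APs in $B$. Delete one element from each of these. The remaining set meets each residue class modulo $d$ in a $k$-AP-free set. Hence $(1-\varepsilon)|B|\le d\,r(\lceil n/d\rceil)$, and \eqref{eq:RQ} follows from \eqref{eq:classes}.

\emph{Step 3: the three conclusions.} The lower bounds in (i) and (ii) come from the subsets of one largest $k$-AP-free set. The lower bound in (iii) comes from its intersection with $[n]_p$, since $pr\to\infty$. For the upper bounds, put $v=\lfloor(1+4\varepsilon)r\rfloor$.

(i) Apply Proposition~\ref{prop:iterate} with $(p,\theta,t)=(\varepsilon,1,0)$. Its hypothesis holds by \eqref{eq:RQ}, because $A_0\varepsilon^{1-k}\le\sqrt Q$. Taking $z=1$ and $u=\varepsilon$ gives $|\F|\le e^{O(\psi(\varepsilon)r)}$. Hence
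\[
 F(n)\le2^v|\F|\le2^{(1+O(\psi(\varepsilon)))r}.
\]

(ii) Apply Lemma~\ref{lem:count} with $a=v$, $\eta=\varepsilon$ and $t=0$. In the given range of $m$ we have $D=A_0\varepsilon^{-k}(v/m)^{k-1}\le\sqrt Q$, so $R(D)\le v$. Together with \eqref{eq:binom}, this gives
\[
 N(n,m,0)\le e^{O(\psi(\varepsilon)m)}\binom rm .
\]

(iii) Apply Proposition~\ref{prop:iterate} with $\varepsilon p$ in place of $p$, and with $\theta=1$ and $t=0$. Again $A_0(\varepsilon p)^{1-k}\le\sqrt Q$. Every $(T,C)\in\F$ has $|T|\ll\varepsilon pr$. Taking $z=p$ and $u=\varepsilon$ gives
\[
 \sum_{(T,C)\in\F}p^{|T|}\le e^{O(\psi(\varepsilon)pr)}=e^{o(pr)}.
\]
Fix $\xi>0$. Since $|C|\le(1+o(1))r$, Chernoff's inequality gives
\[
 \P\bigl(|C\cap[n]_p|>(1+\xi)pr\bigr)\le e^{-c_\xi pr}
\]
for some $c_\xi>0$. This event is independent of the event $T\subseteq[n]_p$, because $T$ and $C$ are disjoint. By the union bound, with high probability there is no pair $(T,C)\in\F$ for which both events occur. In that case every $k$-AP-free subset of $[n]_p$ has at most $(1+\xi+O(\varepsilon))pr$ elements. As $\xi$ was arbitrary, (iii) follows.
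\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BLS} J. Balogh, H. Liu and M. Sharifzadeh, The number of subsets of integers with no $k$-term arithmetic progression, \emph{Int. Math. Res. Not.} (2017), 6168--6186.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

\bibitem{Beh} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Natl. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{CE} P. J. Cameron and P. Erd\H os, On the number of sets of integers with various properties, in \emph{Number Theory (Banff, 1988)}, de Gruyter, 1990, 61--79.

\bibitem{CS} M. Campos and W. Samotij, Towards an optimal hypergraph container lemma, arXiv:2408.06617.

\bibitem{CG} D. Conlon and W. T. Gowers, Combinatorial theorems in sparse random sets, \emph{Ann. of Math.} 184 (2016), 367--454.

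\bibitem{FMS} A. Ferber, G. McKinley and W. Samotij, Supersaturated sparse graphs and hypergraphs, arXiv:1710.04517.

\bibitem{JPPS} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin, Non-existence probabilities and lower tails in the critical regime via Belief Propagation, arXiv:2604.04652.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. 64th FOCS} (2023), 933--973.

\bibitem{KS} G. Kozma and W. Samotij, Lower tails via relative entropy, \emph{Ann. Probab.} 51 (2023), 665--698.

\bibitem{KP} M. Kwan and H. T. Pham, Nonlinear lower-tail large deviations at criticality, arXiv:2610.10233.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, Improved bounds for Szemer\'edi's theorem, arXiv:2402.17995.

\bibitem{MOR} P. Morris, M. Ortega and J. Ru\'e, Counting subsets of integers free of arithmetic configurations, arXiv:2607.17746.

\bibitem{MS} R. Morris and D. Saxton, The number of $C_{2\ell}$-free graphs, \emph{Adv. Math.} 298 (2016), 534--580.

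\bibitem{Nen} R. Nenadov, Small subsets without $k$-term arithmetic progressions, arXiv:2109.02964.

\bibitem{OAI} OpenAI, Quasipolynomial bounds for arithmetic progressions, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Rag} R. Raghavan, Improved bounds for 3-progressions, arXiv:2603.27045.

\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.

\bibitem{Sch} M. Schacht, Extremal results for random discrete structures, \emph{Ann. of Math.} 184 (2016), 333--365.

\bibitem{Sz} E. Szemer\'edi, On sets of integers containing no $k$ elements in arithmetic progression, \emph{Acta Arith.} 27 (1975), 199--245.

\bibitem{Var} P. Varnavides, On certain sets of positive density, \emph{J. London Math. Soc.} 34 (1959), 358--360.

\end{thebibliography}

\end{document}
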